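\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\II}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{{\cal A}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\eop}{\hfill$\Box$\medskip}
\begin{document}

\begin{center}
{\Large\bf A necessary and sufficient condition for stochastic integration against Gaussian processes with stationary increments}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\footnotesize
Let $B$ be a multidimensional Gaussian process with stationary increments, independent identically distributed components and variance function $\sigma^2$. We prove that the smooth approximations of a differential equation driven by $B$, with non-commuting vector fields, converge if and only if $\int_0^1|\frac{d}{dt}\sigma^2(t)|^2dt<\infty$. If this energy is finite, $B$ has a canonical rough path. If it is infinite, no measurable L\'evy area is compatible with the classical integral, and every limit point of the suitably rescaled equation is driven by the Lie brackets of the vector fields. The new noise is Brownian exactly when the energy concentrates at the origin. The threshold $1/4$ for fractional Brownian motion, and the limit theorems of Unterberger and Hairer below it, are special cases. The proofs rest on a reduction of Wick diagrams which determines the size of the rough path up to universal constants.
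\end{quote}

\section{Introduction}

Fractional Brownian motion (fBm) with Hurst index $\alpha\in(0,1)$ is the centered Gaussian process with stationary increments and variance $|t|^{2\alpha}$. This article is about the whole class to which it belongs. By a {\em Gaussian signal} we mean a centered Gaussian process $B_t=(B^{(1)}_t,\ldots,B^{(d)}_t)$, $t\in\R$, $d\ge2$, with $B_0=0$, stationary increments, independent components of the same law, and a continuous variance function
\begin{equation}
\sigma^2(t):=\E[(B_t^{(1)})^2]=\int_\R\Big|\frac{e^{\II\xi t}-1}{\xi}\Big|^2m(d\xi).
\end{equation}
The {\em spectral measure} $m$ is an arbitrary even positive measure with $\int(1+\xi^2)^{-1}m(d\xi)<\infty$. We call the signal {\em smooth} if $m$ has finite moments of all orders. Its paths are then smooth.

Let $\varphi\in L^1(\R)$ be real, with integral $1$ and rapidly decreasing Fourier transform. The {\em mollification}
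\begin{equation}
B_t(\eta):=\int_\R\varphi(r)\,(B_{t-\eta r}-B_{-\eta r})\,dr,\qquad\eta>0,
\end{equation}
is a smooth signal with spectral measure $|\hat\varphi(\eta\xi)|^2m(d\xi)$. Its variance function $\sigma_\eta^2$ converges locally uniformly to $\sigma^2$. For fBm, the Poisson kernel gives the analytic approximation of \cite{Unt09}. Let $V_1,\ldots,V_d$ be smooth vector fields on a Euclidean space, bounded together with their derivatives. The Wong--Zakai problem is to decide whether the solution of
\begin{equation}\label{eq:ode}
dy_t(\eta)=\sum_{i=1}^dV_i(y_t(\eta))\,dB^{(i)}_t(\eta),\qquad y_0(\eta)=x,
\end{equation}
has a limit when $\eta\to0$. If the $V_i$ commute and $B$ has continuous paths, it always does \cite{Doss}. In general, the theory of rough paths \cite{Lyo98} leads one to study the iterated integrals
\[
S^w_{s,t}:=\int_{s<u_1<\cdots<u_n<t}dB^{(i_1)}_{u_1}\cdots dB^{(i_n)}_{u_n},\qquad w=i_1\ldots i_n,
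\]
of the approximations. The first delicate one is the L\'evy area $\cA^{ij}_{s,t}:=\frac12(S^{ij}_{s,t}-S^{ji}_{s,t})$.

For fBm the following is known.

-- If $\alpha>1/4$, the iterated integrals converge. This is due to Coutin and Qian \cite{CQ}; see \cite{Unt09} for the analytic approximation.

-- If $\alpha\le1/4$, the area diverges. Unterberger \cite{Unt08} showed for $\alpha<1/4$ that, multiplied by $\eta^{\frac12(1-4\alpha)}$, it converges in law to a Brownian motion independent of $B$. Hairer \cite{Hai} proved that if the noise in (\ref{eq:ode}) is multiplied by $\eta^{\frac14-\alpha}$ (by $|\log\eta|^{-1/2}$ if $\alpha=1/4$), then the solution converges to a diffusion along the brackets $[V_i,V_j]$.

-- Rough paths above $B$ exist for every $\alpha$ \cite{LV,Unt10,NT}. For $\alpha\le1/4$, none of them depends locally on the increments. Chevyrev and Ferrucci \cite{ChFe} proved this for square integrable rough paths, and Han \cite{Han} removed the integrability assumption.

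For other Gaussian processes there are sufficient conditions. The standard one, due to Friz and Victoir \cite{FV1}, is that the covariance has finite two-dimensional $r$-variation for some $r<2$. Ways to check it are given in \cite{FGGR}, and a criterion based on the Cameron--Martin space in \cite{GK}. To our knowledge, no necessary and sufficient condition has been available. It was also left open whether the area is the only obstruction, and what happens to a given equation, for a general signal, when the area diverges. We answer these questions for all Gaussian signals.

\medskip

A short computation suggests the answer. For a smooth signal, put $G=\frac12\sigma^2$ and $F=G'$, so that the derivative of a component has covariance $F'(u-v)$. One integration by parts (Lemma \ref{lem:area}) gives
\[
\E[(\cA^{12}_{0,1})^2]=\int_0^1\!\!\int_0^1F(u-v)^2\,du\,dv+\mbox{boundary terms}.
\]
We therefore say that a signal has {\em finite energy} if $\sigma^2$ is absolutely continuous on $[0,1]$ and
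\begin{equation}\label{eq:energy}
\int_0^1\Big|\frac{d\sigma^2}{dt}\Big|^2dt<\infty .
\end{equation}
By the Appendix, this is equivalent to $\sum_{n\ge1}n^{-2}\,m([n,n+1))^2<\infty$. For fBm it means $\alpha>1/4$.

We need two more pieces of notation. We fix $\gamma\in(\frac15,\frac14)$, and a rough path will be a $\gamma$-H\"older family $S=(S^w_{s,t})_{|w|\le4}$. The Cameron--Martin space of a component of $B$ consists of the real functions $k_t=\int\frac{e^{\II\xi t}-1}{\II\xi}f(\xi)\,m(d\xi)$, where $f\in L^2(m)$ and $f(-\xi)=\overline{f(\xi)}$, with norm $\|f\|_{L^2(m)}$. We write $\cD$ for the dense subspace where $f$ has compact support. Its elements are smooth.

\medskip\noindent{\bf Theorem A.} {\it Let $B$ be a Gaussian signal.
\begin{itemize}
\item[(i)] Suppose $B$ has finite energy. Then the iterated integrals of $B(\eta)$ converge to a geometric rough path above $B$, in the $\gamma$-H\"older distance on bounded intervals and in every $L^q$, $q<\infty$. The limit does not depend on $\varphi$, and its value on $[s,t]$ is a measurable function of the increments of $B$ in $[s,t]$. The solution of (\ref{eq:ode}) converges locally uniformly in probability.
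\item[(ii)] Suppose $B$ has infinite energy and $[V_i,V_j](x)\ne0$ for some $i,j$. Then there are $c>0$ and times $\delta_\eta\to0$ such that
\[
\PP\big[\,|y_{\delta_\eta}(\eta)-x|\ge c\,\big]\ge c\qquad\mbox{for all small }\eta .
\]
In particular, no subsequence of $y(\eta)$ converges in law in $C([0,1])$. The same holds if $B(\eta)$ is any family of smooth Gaussian signals whose variance functions converge locally uniformly to $\sigma^2$.
\item[(iii)] $B$ has finite energy if and only if there is a measurable real function $a$ such that, for all $k,l\in\cD$, almost surely
\begin{equation}\label{eq:bil}
\begin{split}
&a(B^{(1)}+k,B^{(2)}+l)-a(B^{(1)}+k,B^{(2)})\\
&\qquad-a(B^{(1)},B^{(2)}+l)+a(B^{(1)},B^{(2)})=\int_0^1k\,dl .
\end{split}
\end{equation}
\end{itemize}}

Any definition of $\int_0^1B^{(1)}dB^{(2)}$ which is additive in each path, and agrees with the Riemann integral on smooth paths, satisfies (\ref{eq:bil}). Thus (iii) rules out such a definition without reference to approximations, locality or moments. Parts (i) and (ii) solve the Wong--Zakai problem for every pair of a signal and a system of vector fields:

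\medskip\noindent{\bf Corollary.} {\it Let $B$ have continuous paths. The solutions of (\ref{eq:ode}) converge locally uniformly in probability, for every starting point, if and only if $B$ has finite energy or the vector fields commute.}

\medskip

The second theorem describes the divergence. Let $B$ have infinite energy, and let $B(\eta)$ be a family as in (ii). Put $F_\eta=\frac12(\sigma_\eta^2)'$ and
\begin{equation}
e(\eta):=\int_{-1}^1F_\eta(\tau)^2d\tau,\qquad\rho_\eta(d\tau):=\frac{F_\eta(\tau)^2}{e(\eta)}\,d\tau,\qquad\tilde B(\eta):=e(\eta)^{-1/4}B(\eta).
\end{equation}
We shall see that $e(\eta)\to\infty$. Let $\tilde\cA_t(\eta)=(\tilde\cA^{ij}_{0,t}(\eta))_{i<j}$ be the area of $\tilde B(\eta)$, and let $\tilde y(\eta)$ be the solution of (\ref{eq:ode}) driven by $\tilde B(\eta)$.

\medskip\noindent{\bf Theorem B.} {\it
\begin{itemize}
\item[(i)] Every sequence $\eta\to0$ has a subsequence along which $\rho_\eta$ converges vaguely to a measure $\rho\ne0$, and $(\tilde\cA(\eta),\tilde y(\eta))$ converges in law, locally uniformly, to a pair $(W,\tilde y)$. The components of $W$ are centered and uncorrelated. Their increments over intervals $I,J$ satisfy
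\begin{equation}\label{eq:covW}
\E[W^{ij}_IW^{ij}_J]=\int_\R|I\cap(J+\tau)|\,\rho(d\tau).
\end{equation}
Moreover $\tilde y$ solves the rough differential equation
\begin{equation}\label{eq:limit}
d\tilde y=\sum_{i<j}[V_i,V_j](\tilde y)\,dW^{ij},\qquad\tilde y_0=x,
\end{equation}
where the second-order iterated integrals of $W$ are the $L^2$ limits of those of its piecewise linear interpolations on regular partitions.
\item[(ii)] $W$ is a Brownian motion if and only if $\rho=\delta_0$. If $\rho_\eta\to\delta_0$, the whole family converges, $W$ is standard, and (\ref{eq:limit}) is a Stratonovich equation. For mollifications, the convergence then holds jointly with the finite-dimensional marginals of $B$, and $W$ is independent of $B$.
\end{itemize}}

Here are some consequences and examples.

1. If $\varphi$ has compact support and $\sigma^2$ is $C^1$ away from $0$, then $F_\eta$ stays locally bounded away from $0$, so $\rho_\eta\to\delta_0$. No scaling property is needed. For fBm and the Poisson kernel the same conclusion follows from $|F_\eta(\tau)|\le C|\tau|^{2\alpha-1}$. In this way Theorem B contains the limit theorems for fBm in \cite{Unt08} and \cite{Hai}.

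2. Finite energy implies $\sigma^2(t)=o(t^{1/2})$, by the Cauchy--Schwarz inequality. So the exponent $1/4$ is a barrier for all Gaussian signals. On the barrier, the measure $m(d\xi)=|\xi|^{1/2}\log(2+|\xi|)^{-\beta}d\xi$ gives finite energy exactly when $\beta>1/2$. Its covariance has infinite $r$-variation for every $r<2$. It is at such critical regularities that part (i) of Theorem A goes beyond \cite{FV1}.

3. The H\"older exponent does not decide the question. The random Weierstrass function, with $m=\sum_{n\ge1}2^{n(2-2\alpha)}(\delta_{2^n}+\delta_{-2^n})$, has finite energy only for $\alpha>1/2$. For $\alpha\le1/2$, its $F_\eta$ is a lacunary sine series and $\rho$ is a multiple of Lebesgue measure. Then (\ref{eq:covW}) forces $W_t=tW_1$, and (\ref{eq:limit}) is an ordinary differential equation with random coefficients.

4. Within our class, convergence of the area implies convergence of everything. This fails without stationarity. Take $\frac14<\alpha<\frac13$ and three independent copies of
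\[
\sum_n10^{-n\alpha}\big(\zeta_n\cos(10^nt)+\zeta_n'\cos(2\cdot10^nt)+\zeta''_n\sin(3\cdot10^nt)\big),
\]
with independent standard Gaussian coefficients. The areas of the partial sums converge, because no frequency carries both a sine and a cosine. But $S^{123}$ contains resonant terms of size $10^{n(1-3\alpha)}$.

\medskip

All the results come from one two-sided estimate. For a smooth signal and $h>0$, put
\[
\cE(h):=h\int_0^hF(\tau)^2d\tau,\qquad M_h:=h^\gamma\max_{1\le|w|\le4}\ \sup_{0\le s<t\le h}\frac{|S^w_{s,t}|^{1/|w|}}{|t-s|^{\gamma}} .
\]
Theorem \ref{th:size} states that $\|M_h\|_{L^q}$ is comparable to $\cE(h)^{1/4}$, with constants that depend neither on the signal nor on $h$. To prove it we expand moments in Wick diagrams, as \cite{Unt08} does for the area, and integrate by parts. Integration by parts in such diagrams is the idea used by Hairer \cite{Hai} for mollified fBm; see also Cass and Ferrucci \cite{CaFe}. We use it in a form in which only the $L^2$ norm of $F$ survives.

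Section 1 contains the diagram estimates, Section 2 the proof of Theorem A, and Section 3 that of Theorem B. The Appendix compares the energy with the spectral measure.

\medskip

We use standard facts on Wiener chaos \cite{Jan}, in particular the equivalence of $L^q$ norms on a finite sum of chaoses. We also use the following facts on rough paths.

(R1) {\em Kolmogorov's criterion} \cite[Appendix A]{FV2}. Suppose a family of random geometric rough paths on $[0,1]$ satisfies $\|S^w_{s,t}\|_{L^q}\le C_q(K|t-s|^{1/4})^{|w|}$ for all $q<\infty$. Then $\|M_1\|_{L^q}\le C_q'K$, and the family is tight for the $\gamma$-H\"older topology. If in addition each $S^w_{s,t}$ converges in $L^2$, then the rough paths converge in every $L^q$ for the $\gamma$-H\"older distance.

(R2) {\em Continuity} \cite{Lyo98,FV2}. The solution of $dy=\sum V_i(y)dB^{(i)}$ is a continuous function of the geometric rough path.

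(R3) {\em Davie's expansion} \cite{Dav}, \cite[Chapter 10]{FV2}. Regard vector fields as differential operators, and put $V_w=V_{i_1}\cdots V_{i_n}{\rm Id}$. For $0\le s<t\le h$,
\begin{equation}\label{eq:davie}
\Big|y_t-y_s-\sum_{1\le|w|\le4}V_w(y_s)S^w_{s,t}\Big|\le C\Big(M_h\,\frac{|t-s|^\gamma}{h^\gamma}\Big)^5,
\end{equation}
where $C$ depends only on $\gamma$ and the vector fields. For a geometric rough path with H\"older exponent in $(\frac13,\frac12)$, the expansion to order two with a remainder $O(|t-s|^\theta)$, $\theta>1$, characterizes the solution.

\section{Moments of the iterated integrals}

Subsection 1.1 introduces the diagrams. Subsection 1.2 reduces them and bounds them. Subsection 1.3 deduces the size of the rough path. Throughout this section the signal is smooth, so $F$ is smooth and odd.

\subsection{Definitions and combinatorial arguments}

Let $I_p=[s_p,t_p]$, $p=1,\ldots,r$, be intervals and let $w_1,\ldots,w_r$ be words. The integration variables of $S^{w_p}_{I_p}$ form a {\em chain} $s_p<u_1<\cdots<u_{|w_p|}<t_p$, and each of them carries a letter. Wick's formula gives
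\begin{equation}\label{eq:wick}
\E\Big[\prod_{p=1}^rS^{w_p}_{I_p}\Big]=\sum_\pi\int\prod_{(u,v)\in\pi}F'(u-v).
\end{equation}
The sum runs over the pairings $\pi$ of all the variables in which paired variables carry the same letter. The integral is over the product of the $r$ simplices. We recall three variants.

-- The joint cumulant is the sum over the pairings which connect all the chains.

-- For $r=2$, the pairings with exactly $j$ pairs between the two chains give the scalar product of the projections on the $j$-th chaos.

-- If the factors are built from different mollifications of one signal, then $F'$ is replaced, for each pair, by the corresponding covariance.

Integration by parts leads out of this family of integrals, so we enlarge it.

\begin{Definition}
A diagram on $I_1,\ldots,I_r$ consists of the following data.
\begin{itemize}
\item For each $p$, a chain of vertices $s_p<u_1<\cdots<u_k<t_p$, with $k\ge0$. The vertices $s_p,t_p$ are fixed and the others are free. Different chains have different vertices.
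\item A finite set of edges, with loops and multiple edges allowed. Each edge $e$ has two ends $x,y$, attached to vertices, and carries a smooth function $G_e$, with derivative $F_e$. If both ends are in the same chain, we call $e$ internal and require $F_e(0)=0$.
\item For each free vertex, a mark on exactly one of the ends attached to it. There are no other marks.
\end{itemize}
The factor of $e$ is obtained by differentiating $G_e(x-y)$ once with respect to each marked end, and then substituting the vertices for $x$ and $y$. The value of the diagram is the integral of the product of these factors over the free vertices.
\end{Definition}

We call an edge {\em plain}, {\em simple} or {\em double} if it has $0$, $1$ or $2$ marks. Up to sign, its factor is then $G_e$, $F_e$ or $F_e'$. A simple edge is drawn as an arrow from its marked end to its other end. A diagram without double edges is {\em reduced}. Each term of (\ref{eq:wick}) is, up to sign, a diagram in which all edges are double.

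A loop is internal and carries at most one mark. Hence a diagram with a marked loop has value $0$.

\subsection{Reduction of the diagrams}

\begin{Lemma}\label{lem:red}
The value of a diagram with $n$ edges is a sum, with signs, of at most $C_n$ values of reduced diagrams. These have the same edges as the original diagram, with the same functions, and each end of an edge stays in its chain.
\end{Lemma}

\noindent{\bf Proof.} Let $e$ be a double edge. Its ends are attached to two distinct free vertices $u$ and $v$. Let $u^-<u<u^+$ be the neighbours of $u$ in its chain. The factor of $e$ is $\partial_uf$, where $f$ is the factor of $e$ with the mark at $u$ removed. If $g$ is the product of the other factors, then
\begin{equation}\label{eq:ibp}
\int_{u^-}^{u^+}(\partial_uf)\,g\,du=fg\big|_{u=u^+}-fg\big|_{u=u^-}-\int_{u^-}^{u^+}f\,\partial_ug\,du .
\end{equation}
The first two terms are diagrams in which the mark at $u$ is erased and $u$ is merged with a neighbour. All the other ends attached to $u$ are unmarked. So, by the product rule, the last term is a sum of diagrams in which the mark at $u$ has moved to one of these ends. In every case, each free vertex still has exactly one mark.

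It remains to show that repeating this step ends the reduction. Let $T(u)$ be the set of free vertices from which $u$ can be reached by following arrows, $u$ included. At most one arrow leaves each vertex, and none leaves $u$. So $T(u)$ is a tree with root $u$. We use induction on the triple
\[
(\mbox{number of free vertices},\ \mbox{number of double edges},\ |T(u)|),
\]
in lexicographic order, where $u$ is a chosen end of a double edge. There are three kinds of terms in (\ref{eq:ibp}).

(a) In the boundary terms, the number of free vertices decreases.

(b) If the mark moves to a plain edge, that edge and $e$ both become simple. The number of double edges decreases.

(c) Otherwise the mark moves to an arrow $e'$ from some vertex $z$ to $u$. Then $e'$ becomes double and $e$ becomes an arrow from $v$ to $u$, so the first two numbers are unchanged. We choose $z$ as the next vertex. Still no arrow leaves $u$, so the new arrow creates no path to $z$. Hence the new tree $T(z)$ is the former subtree of $T(u)$ rooted at $z$, which is strictly smaller.

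The triple decreases in each case, and its entries are bounded in terms of $n$. \eop

If the ends $x,y$ of an edge $e$ lie in the chains $p,p'$, we write $D_e:=I_p-I_{p'}$ for the range of $x-y$.

\begin{Proposition}\label{prop:bound}
Let the intervals $I_p$ have length at most $h$. Consider a pairing as in (\ref{eq:wick}), with $n$ pairs $e=(u_e,v_e)$. Let $F_e$ be smooth functions, with $F_e(0)=0$ when $e$ is internal. Then
\begin{equation}\label{eq:bound}
\Big|\int\prod_eF_e'(u_e-v_e)\Big|\le C_n\prod_eh^{1/2}\|F_e\|_{L^2(D_e)} .
\end{equation}
More precisely, the integral is a signed sum of at most $C_n$ reduced diagrams, each of which satisfies this bound. If, in such a diagram, some edge does not belong to a cycle of two arrows, then one of the factors $h^{1/2}\|F_e\|_{L^2(D_e)}$ may be replaced by $\|F_e\|_{L^1(D_e)}$.
\end{Proposition}

\noindent{\bf Proof.} Choose for $G_e$ a primitive of $F_e$ which vanishes at a point of $D_e$. Then
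\begin{equation}\label{eq:L1}
\sup_{D_e}|G_e|\le\|F_e\|_{L^1(D_e)}\le(2h)^{1/2}\|F_e\|_{L^2(D_e)}.
\end{equation}
Apply Lemma \ref{lem:red}, and consider one of the reduced diagrams. We may assume it has no marked loop. Take absolute values, let each free vertex range over its whole interval, and bound the plain edges by (\ref{eq:L1}).

Exactly one arrow leaves each free vertex. If a free vertex receives no arrow, we integrate it out, at the cost of $\|F_e\|_{L^1(D_e)}$, where $e$ is the arrow leaving it. We repeat this as long as possible. In the end every remaining free vertex emits one arrow and receives at least one. So the remaining arrows form disjoint cycles, each of length $k\ge2$.

The integral over such a cycle is the trace of a product of $k$ integral operators with kernels $|F_e(\pm(u-v))|$. Each has Hilbert--Schmidt norm at most $h^{1/2}\|F_e\|_{L^2(D_e)}$, and operator norm at most $\|F_e\|_{L^1(D_e)}$ by Schur's test. Since $k\ge2$, the trace is bounded by the product of the Hilbert--Schmidt norms. If $k\ge3$, one of them may be replaced by the operator norm. This proves both assertions. \eop

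\subsection{The size of the rough path}

Put $\bar G(h):=\sup_{[0,h]}G$. By the Cauchy--Schwarz inequality,
\[
\bar G(h)\le\int_0^h|F|\le\cE(h)^{1/2}.
\]
Applying (\ref{eq:wick}) with $r=2$ and Proposition \ref{prop:bound}, we get, for every word $w$,
\begin{equation}\label{eq:moment}
\E[(S^w_{s,s+h})^2]\le C_{|w|}\,\cE(h)^{|w|/2}.
\end{equation}

\begin{Lemma}\label{lem:area}
The areas $\cA^{ij}$, $i<j$, are centered and mutually uncorrelated. For intervals $I,J\subset[0,h]$,
\begin{equation}\label{eq:area}
\E[\cA^{ij}_I\cA^{ij}_J]=\int_I\!\int_JF(u-v)^2\,du\,dv+O\big(\bar G(h)\,\cE(h)^{1/2}\big).
\end{equation}
Moreover,
\begin{equation}\label{eq:lower}
\cE(h)\le C\big(\E[(\cA^{ij}_{0,h})^2]+\bar G(h)^2\big).
\end{equation}
The constants are universal.
\end{Lemma}

\noindent{\bf Proof.} The first statement follows by changing the sign of one component of $B$. Let $s,s'$ be the left ends of $I,J$. Then
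\[
\E[S^{ij}_IS^{ij}_J]=\int_I\!\int_J\big\{G(u-s')+G(v-s)-G(s-s')-G(u-v)\big\}F'(u-v)\,du\,dv .
\]
In each of the first three terms, we integrate $F'(u-v)$ with respect to a variable which does not occur in the other factor. This bounds the term by $C\bar G(h)\int_0^h|F|$. In the last term we integrate by parts in $u$. This gives $\int\!\!\int F(u-v)^2$, plus boundary terms with the same bound. Finally, $S^{ij}_I-\cA^{ij}_I$ is half the product of the increments of $B^{(i)}$ and $B^{(j)}$ over $I$, so its $L^2$ norm is at most $\bar G(h)$. Together with (\ref{eq:moment}), this proves (\ref{eq:area}).

For $I=J=[0,h]$, the main term is
\[
2\int_0^h(h-\tau)F(\tau)^2d\tau\ge2\,\cE(h/2)\ge c\,\cE(h),
\]
by the doubling property in Lemma \ref{lem:spec}(c). Young's inequality applied to the error term gives (\ref{eq:lower}). \eop

\begin{Theorem}\label{th:size}
Let $4\le q<\infty$. There is a constant $C$, depending only on $q,\gamma,d$, such that for every smooth Gaussian signal and every $h>0$,
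\[
C^{-1}\cE(h)^{1/4}\le\|M_h\|_{L^q}\le C\,\cE(h)^{1/4}.
\]
\end{Theorem}

\noindent{\bf Proof.} Replacing $B_t$ by $B_{ht}$, we may take $h=1$. For $h'\le1$ we have $\cE(h')\le h'\cE(1)$. By (\ref{eq:moment}) and the equivalence of norms on Wiener chaos, (R1) applies with $K=\cE(1)^{1/4}$. This is the upper bound. The lower bound follows from (\ref{eq:lower}), because $|\cA^{12}_{0,1}|\le M_1^2$ and $\bar G(1)\le\E[M_1^2]$. \eop

\section{Convergence and divergence of the approximations}

We now prove Theorem A and its Corollary. An index $\eta$ refers to the signal $B(\eta)$. We begin with the behaviour of the energy in the limit.

\begin{Lemma}\label{lem:infty}
Let $B$ have infinite energy, and let $B(\eta)$ be smooth signals with $\sigma_\eta^2\to\sigma^2$ locally uniformly. Then $\cE_\eta(h)\to\infty$ for every $h>0$.
\end{Lemma}

\noindent{\bf Proof.} Otherwise $\cE_\eta(h)$ is bounded along a subsequence, and by doubling so is $\cE_\eta(1)$. Then $\sigma_\eta^2$ is bounded in the Sobolev space $H^1(0,1)$ along this subsequence. By weak compactness its limit $\sigma^2$ lies in $H^1(0,1)$, a contradiction. \eop

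\noindent{\bf Proof of Theorem A(i).} Let $B(\eta)$ and $\check B(\eta')$ be mollifications by $\varphi$ and $\psi$. The covariance of the derivatives of their $i$-th components, at times $u$ and $v$, is\[
\int e^{\II\xi(u-v)}b(\xi)\,m(d\xi)=F_{[b]}'(u-v),\qquad b(\xi)=\hat\varphi(\eta\xi)\overline{\hat\psi(\eta'\xi)},
\]
where $F_{[b]}$ is defined in (\ref{eq:Fb}). If $b$ is real and even, as it is for an autocovariance, then $F_{[b]}(0)=0$. All such multipliers $b$ are uniformly bounded, and they tend to $1$ pointwise as $\eta,\eta'\to0$. By Lemma \ref{lem:spec} and dominated convergence, the functions $F_{[b]}$ are bounded in $L^2_{\rm loc}$, and the difference of any two of them tends to $0$ in $L^2_{\rm loc}$.

Fix $w$ and $s<t$, and let $S,\check S$ be the corresponding iterated integrals of $B(\eta),\check B(\eta')$. The three quantities $\E[S^2]$, $\E[S\check S]$ and $\E[\check S^2]$ are sums over the same pairings. Only the functions $F_{[b]}$ on the edges differ, and internal edges always carry autocovariances. The left side of (\ref{eq:bound}) is multilinear in the $F_e$. Changing one edge at a time, we see that the three quantities differ by $o(1)$. Hence $\E[(S-\check S)^2]\to0$. So $S^w_{s,t}(\eta)$ converges in $L^2$, and the limit does not depend on the mollifier.

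On a bounded time interval we have $\cE_\eta(h)\le Ch$, uniformly in $\eta$. Therefore (\ref{eq:moment}) and (R1) give convergence of the rough paths, and (R2) gives convergence of $y(\eta)$.

For locality, take $\varphi$ supported in $[-1,1]$. If $\eta<\eps$, then $S_{s+\eps,t-\eps}(\eta)$ depends only on the increments of $B$ in $[s,t]$. Let $\eta\to0$ and then $\eps\to0$, using the continuity of the limit. \eop

\noindent{\bf Proof of Theorem A(ii).} Fix $\eps\in(0,1]$, to be chosen below. The function $h\mapsto\cE_\eta(h)$ is continuous, nondecreasing and zero at $0$. By Lemma \ref{lem:infty}, for small $\eta$ there is $\delta=\delta_\eta$ with
\[
\cE_\eta(\delta_\eta)=\eps^2,\qquad\mbox{and}\qquad\delta_\eta\to0 .
\]
By local uniform convergence of the variance functions, $\bar G_\eta(\delta_\eta)\to0$. By Theorem \ref{th:size}, $\|M_\delta\|_{L^q}\le C_q\eps^{1/2}$. The expansion (\ref{eq:davie}) on $[0,\delta]$ can be written
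\[
y_\delta(\eta)-x=Z+Z_1+Z_2,\qquad Z:=\sum_{i<j}[V_i,V_j](x)\,\cA^{ij}_{0,\delta}(\eta),
\]
with the following remainders.

The term $Z_1$ collects the first order and the symmetric part of the second order. It is a polynomial in $B_\delta(\eta)$ without constant term, so it tends to $0$ in $L^4$. The term $Z_2$ satisfies $|Z_2|\le C(M_\delta^3+M_\delta^4+M_\delta^5)$, so $\|Z_2\|_{L^4}\le C\eps^{3/2}$.

Now $\|Z\|_{L^4}\le C\eps$. The areas are uncorrelated and one of the brackets is nonzero, so (\ref{eq:lower}) gives $\liminf_{\eta\to0}\|Z\|_{L^2}\ge c_0\eps$ with $c_0>0$. None of these constants depends on $\eps$. Choose $\eps$ so small that $C\eps^{3/2}\le c_0\eps/4$. Then, for all small $\eta$,
\[
\|y_\delta(\eta)-x\|_{L^2}\ge c_0\eps/2,\qquad\|y_\delta(\eta)-x\|_{L^4}\le C'\eps .
\]
The Paley--Zygmund inequality gives the stated lower bound. Since $\delta_\eta\to0$, no subsequence is tight in $C([0,1])$. \eop

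\noindent{\bf Proof of Theorem A(iii).} If the energy is finite, let $a$ be the almost sure limit of $S^{12}_{0,1}(\eta)$ along a subsequence, with $\varphi$ compactly supported. Cameron--Martin shifts preserve null sets, so (\ref{eq:bil}) follows from the bilinearity of the approximations.

For the converse we use the classical symmetrization argument for measurable polynomials. Suppose $a$ exists, and put $\beta(k,l):=\int_0^1k\,dl$. Let $k_1,\ldots,k_N\in\cD$ be orthonormal. Let $\zeta_n$ and $\zeta_n'$ be the standard Gaussian coordinates of $B^{(1)}$ and $B^{(2)}$ along $k_n$. Take new independent standard Gaussian variables $\hat\zeta_n,\hat\zeta_n'$, and set
\[
k=\sum_n(\hat\zeta_n-\zeta_n)k_n,\qquad l=\sum_n(\hat\zeta'_n-\zeta'_n)k_n .
\]
Given $B$, the coefficients of $(k,l)$ have a density on $\R^{2N}$. By Fubini's theorem, (\ref{eq:bil}) holds almost surely for this random pair. Adding $k$ or $l$ only resamples some coordinates, so each of the four terms on the left of (\ref{eq:bil}) has the law of $a(B^{(1)},B^{(2)})$. Hence, for every $R$,
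\[
\PP[\,|\beta(k,l)|>4R\,]\le4\,\PP[\,|a(B^{(1)},B^{(2)})|>R\,].
\]
The variable $\beta(k,l)$ belongs to a second chaos and has variance $4\sum_{n,p}\beta(k_n,k_p)^2$. By the Paley--Zygmund inequality, this sum is bounded by a constant which does not depend on the orthonormal family. So $\beta$ extends to a Hilbert--Schmidt form on the Cameron--Martin space.

Mollification acts on that space as the multiplier $T_\eta=\hat\varphi(\eta\,\cdot)$. It preserves $\cD$ and has norm at most $\|\varphi\|_{L^1}$. For an orthonormal basis $(k_n)$ contained in $\cD$,
\[
\E[(S^{12}_{0,1}(\eta))^2]=\sum_{n,p}\beta(T_\eta k_n,T_\eta k_p)^2\le\|\varphi\|_{L^1}^4\|\beta\|_{\rm HS}^2 .
\]
Thus the area of $B(\eta)$ is bounded in $L^2$. By (\ref{eq:lower}), $\cE_\eta(1)$ is bounded, and by Lemma \ref{lem:infty} the energy of $B$ is finite. \eop

\noindent{\bf Proof of the Corollary.} Only the commuting case remains. In that case $y_t(\eta)=\exp(\sum_iB^{(i)}_t(\eta)V_i)\,x$. Moreover,
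\[
\E\sup_{t\le T}|B_t(\eta)-B_t|\le\int|\varphi(r)|\ \E\sup_{t\le T}|B_{t-\eta r}-B_{-\eta r}-B_t|\,dr .
\]
The last expectation is at most $2\,\E\sup_{t\le T}|B_t|<\infty$, and it tends to $0$ for each $r$. Dominated convergence concludes the proof. \eop

\section{Convergence in law of the rescaled solutions}

This section proves Theorem B. We have $e(\eta)=2\cE_\eta(1)\to\infty$ by Lemma \ref{lem:infty}. The signal $\tilde B(\eta)$ has
\[
\tilde F_\eta=e(\eta)^{-1/2}F_\eta,\qquad\tilde G_\eta=e(\eta)^{-1/2}G_\eta .
\]
So $\tilde G_\eta\to0$ locally uniformly, while $\tilde F_\eta$ is bounded in $L^2_{\rm loc}$ by doubling. From now on, constants may depend on a time horizon $T$, but not on $\eta$.

By (\ref{eq:moment}) and (R1), the rough paths $\tilde S(\eta)$ of $\tilde B(\eta)$ are tight, and all their moments are bounded. The measures $\rho_\eta$ are locally bounded, and $\rho_\eta([-1,1])=1$. So we may fix a subsequence along which $\rho_\eta\to\rho\ne0$ vaguely, and $\tilde S(\eta)$ converges in law, on every bounded interval, to a geometric rough path $\tilde S$. The moments converge as well.

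The first level of $\tilde S$ vanishes, because $\tilde G_\eta\to0$. By Chen's relation, its area is then the increment of a process $W$. The error term in (\ref{eq:area}) tends to $0$, which gives (\ref{eq:covW}).

It remains to identify the third and fourth levels. We view $\tilde S_{s,t}$ as an element of the truncated tensor algebra over $\R^d$, with basis $(e_i)$, and write $\tilde S^{(n)}$ for its part of degree $n$. Let $L^{(n)}$ be the part of degree $n$ of $\log\tilde S$, and define $L^{(n)}(\eta)$ in the same way from $\tilde S(\eta)$.

\begin{Lemma}\label{lem:blocks}
Divide $[s,t]\subset[0,T]$ into consecutive intervals $I_1,\ldots,I_N$ of length $h$. Then, for $n=3,4$,
\[
\E\Big|\sum_kL^{(n)}_{I_k}\Big|^2\le Ch^{(n-2)/2}.
\]
\end{Lemma}

\noindent{\bf Proof.} By the shuffle identities, each coordinate of $L^{(n)}_I(\eta)$ is a fixed linear combination of the $\tilde S^w_I(\eta)$ with $|w|=n$. We estimate the chaos components of $\sum_kL^{(n)}_{I_k}(\eta)$ and then let $\eta\to0$, with the partition fixed.

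{\em Order $0$.} Running a Gaussian signal backwards on $I$ preserves the law of its increments and changes the sign of $\log\tilde S_I(\eta)$. So the expectation is zero.

{\em Order $1$.} This component occurs only for $n=3$. Put $I=[u_0,u_1]$. Contracting two of the three variables shows that the first chaos component of $\tilde S^w_I(\eta)$ is a combination of integrals $\int_Ig(u)\,d\tilde B^{(i)}_u(\eta)$, where $g(u)$ is one of
\[
\tilde G_\eta(u-u_0),\qquad\tilde G_\eta(u_1-u),\qquad\tilde G_\eta(u_1-u_0).
\]
These functions have bounded total variation, uniformly in $\eta$. After an integration by parts, the $L^2$ norm of such an integral is at most $C\sup_{[0,h]}\tilde G_\eta^{1/2}$, which tends to $0$.

{\em Orders $\ge2$.} For $|j|<N$ put
\[
\theta_j:=h^{1/2}\|\tilde F_\eta\|_{L^2((j-1)h,(j+1)h)} .
\]
Then $\theta_j\le Ch^{1/2}$ and $\sum_j\theta_j^2\le Ch$. The scalar product of the components of order $\ge2$ of $\tilde S^w_{I_k}(\eta)$ and $\tilde S^{w'}_{I_l}(\eta)$ is a sum of Wick integrals with $n$ edges, at least two of which join the two chains. By Proposition \ref{prop:bound}, it is at most $C\theta_{k-l}^2h^{(n-2)/2}$ in absolute value. The sum over $k,l$ is at most $CNh\cdot h^{(n-2)/2}$, and $Nh\le T$. \eop

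\noindent{\bf Proof of Theorem B(i).} Put ${\bf w}_I:=L^{(2)}_I=\sum_{i<j}W^{ij}_I[e_i,e_j]$. Since $L^{(1)}=0$, Chen's relation and the Campbell--Hausdorff formula give
\[
\tilde S^{(3)}_{s,t}=\sum_kL^{(3)}_{I_k},\qquad
\tilde S^{(4)}_{s,t}=\sum_kL^{(4)}_{I_k}+\sum_{k<l}{\bf w}_{I_k}\otimes{\bf w}_{I_l}+\frac12\sum_k{\bf w}_{I_k}\otimes{\bf w}_{I_k}.
\]
Let $h\to0$ and use Lemma \ref{lem:blocks}. We find that $\tilde S^{(3)}=0$. The tensors $[e_i,e_j]\otimes[e_{i'},e_{j'}]$, $i<j$, $i'<j'$, are linearly independent. So we also find that
\[
\tilde S^{(4)}_{s,t}=\sum_{i<j,\ i'<j'}\mathbb W^{ij,i'j'}_{s,t}\,[e_i,e_j]\otimes[e_{i'},e_{j'}],
\]
where $\mathbb W_{s,t}$ is the $L^2$ limit of the second-order iterated integrals of the piecewise linear interpolations of $W$. Chen's relation and the H\"older bounds for $\tilde S$ show that $(W,\mathbb W)$ is a geometric rough path with exponent $2\gamma\in(\frac25,\frac12)$.

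By (R2), $\tilde y(\eta)$ converges in law, jointly with $\tilde S(\eta)$, to the solution $\tilde y$ driven by $\tilde S$. Write $U_{ij}=[V_i,V_j]$. The expansion (\ref{eq:davie}) for $\tilde y$ reads
\[
\tilde y_t-\tilde y_s=\sum U_{ij}(\tilde y_s)W^{ij}_{[s,t]}+\sum(U_{ij}U_{i'j'}{\rm Id})(\tilde y_s)\,\mathbb W^{ij,i'j'}_{s,t}+O(|t-s|^{5\gamma}).
\]
Since $5\gamma>1$, (R3) shows that $\tilde y$ solves (\ref{eq:limit}). \eop

\noindent{\bf Proof of Theorem B(ii).} By (\ref{eq:covW}), $\E[(W^{ij}_t)^2]=\int(t-|\tau|)_+\,\rho(d\tau)$. This function of $t$ determines the even measure $\rho$, and it is linear only if $\rho$ is a multiple of $\delta_0$. In that case $\rho=\delta_0$, because $\rho_\eta([-1,1])=1$. So $W$ can be a Brownian motion only if $\rho=\delta_0$.

Conversely, suppose $\rho=\delta_0$. For $0<\eps<T$,
\[
\|\tilde F_\eta\|_{L^1(-T,T)}\le C\eps^{1/2}+C\rho_\eta(\{\eps\le|\tau|\le T\})^{1/2},
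\]
so $\tilde F_\eta\to0$ in $L^1_{\rm loc}$. Consider a joint cumulant of $r\ge3$ rescaled areas. It is a combination of Wick integrals with $r$ edges which connect $r$ chains. By Lemma \ref{lem:red}, the edges of the resulting reduced diagrams still connect the $r$ chains. These edges cannot all lie on cycles of two arrows, since $r/2$ such cycles connect at most $r/2+1<r$ chains. By the last part of Proposition \ref{prop:bound}, each reduced diagram is therefore $O(\|\tilde F_\eta\|_{L^1(-T,T)})$, and the cumulant tends to $0$.

Hence $W$ is Gaussian. By (\ref{eq:covW}) it is a standard Brownian motion. Its piecewise linear interpolations give the Stratonovich iterated integrals, so (\ref{eq:limit}) is a Stratonovich equation. If $\rho_\eta\to\delta_0$, all limit points have this same law, and the whole family converges.

For mollifications, the rescaled areas lie in the second chaos of $B$ and have Gaussian limits. The Peccati--Tudor theorem \cite{PT} states that a vector of elements of fixed chaoses converges to a Gaussian vector if its covariance matrix converges and each component has a Gaussian limit. We apply it to finitely many values of $B$ and of $\tilde\cA(\eta)$. The first and second chaoses are orthogonal, so $W$ is independent of $B$. \eop

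\section{Appendix}

We compare the energy with the spectral measure. For a positive measure $\mu$ on $\R$, put
\[
{\cal N}(\mu)^2:=\sum_{n\in\Z}\frac{\mu([n,n+1))^2}{1+n^2}.
\]
For a function $b\in L^1(m)$, put
\begin{equation}\label{eq:Fb}
F_{[b]}(\tau):=\int_\R\frac{e^{\II\xi\tau}-{\bf 1}_{|\xi|\le1}}{\II\xi}\,b(\xi)\,m(d\xi).
\end{equation}
If $b$ is real and even, $F_{[b]}$ is odd. In particular $F_\eta=F_{[b]}$ for $b=|\hat\varphi(\eta\,\cdot)|^2$, and $F=F_{[1]}$ for a smooth signal. Part (b) below adapts Wiener's classical argument that a function with nonnegative Fourier coefficients, square integrable near the origin, is square integrable.

\begin{Lemma}\label{lem:spec}
\begin{itemize}
\item[(a)] For every $L\ge1$, $\|F_{[b]}\|_{L^2(-L,L)}\le C_L\,{\cal N}(|b|m)$.
\item[(b)] If $B$ has finite energy, then ${\cal N}(m)\le C\|F\|_{L^2(0,1)}$, where $F=\frac12(\sigma^2)'$.
\item[(c)] $B$ has finite energy if and only if ${\cal N}(m)<\infty$. Every smooth signal has the doubling property $\cE(Lh)\le C_L\,\cE(h)$, for $h>0$ and $L\ge1$.
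\end{itemize}
The constants do not depend on the signal.
\end{Lemma}

\noindent{\bf Proof.} (a) The frequencies $|\xi|\le1$ contribute at most $|\tau|\,(|b|m)([-1,1])$. Let $\nu={\bf 1}_{|\xi|>1}\,b\,m/(\II\xi)$. Choose an integrable $\chi\ge0$ with $\chi\ge1$ on $[-L,L]$ and $\hat\chi$ supported in $[-1,1]$, for instance a multiple of a dilated Fej\'er kernel. Then
\[
\int\chi(\tau)\Big|\int e^{\II\xi\tau}\nu(d\xi)\Big|^2d\tau\le C_L\,(|\nu|\otimes|\nu|)(\{|\xi-\xi'|\le1\})\le C_L'\sum_n|\nu|([n,n+1))^2 .
\]
The last sum is at most $C{\cal N}(|b|m)^2$.

(b) Let $\Phi=\|F\|_{L^2(0,1)}$, so that $\sigma^2\le2\Phi$ on $[0,1]$. Let $\mu={\bf 1}_{|\xi|>1}\,\xi^{-2}m$. We have $\sigma^2(1)\ge c\,m([-1,1])$ and $\int_0^1\sigma^2\ge c\,\mu(\R)$, so both masses are at most $C\Phi$. Consequently the even function
\[
g(\tau):=\int e^{\II\xi\tau}\mu(d\xi)=\mu(\R)-G(\tau)+\int_{|\xi|\le1}\frac{1-\cos\xi\tau}{\xi^2}\,m(d\xi)
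\]
has norm at most $C\Phi$ in $H^1(-1,1)$.

Choose an even $\chi\in C_c^\infty(-1,1)$ with $\hat\chi\ge0$ everywhere and $\hat\chi\ge1$ on $[-1,1]$. A multiple of the convolution square of an even bump function will do. The Fourier transform of $\chi g$ is $\hat\chi*\mu$. By positivity, it is at least $\mu([n,n+1))$ on $[n,n+1)$. Plancherel's theorem gives
\[
\sum_n(1+n^2)\,\mu([n,n+1))^2\le C\|\chi g\|_{H^1}^2\le C\Phi^2 .
\]
With the bound on $m([-1,1])$, this proves (b).

(c) One implication is (b). If ${\cal N}(m)<\infty$, then by (a) the variance functions of the mollifications are bounded in $H^1(0,1)$, so their limit $\sigma^2$ lies in that space. For the doubling property, apply (a) with $b=1$, and then (b), to the signal $t\mapsto B_{ht}$. Its function $F$ is $\tau\mapsto hF(h\tau)$, whose squared norm in $L^2(0,L)$ is $\cE(Lh)/L$. \eop

\end{document}
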